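\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\MF}{\mathcal M_F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\1}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Planar neutral populations and super-Brownian motion]
{Neutral populations in the plane and universality of super-Brownian motion}
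\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rare type in a planar two-type population rescales to
super-Brownian motion whenever the dynamics have finite range, are noisy
exactly where the types meet, and preserve mass and first moment in the mean.
No dual process, monotonicity or small parameter is assumed. The branching rate
is always $4\pi\sqrt{\det a}$, where $a$ is the diffusion matrix. Starting from a
single mutant, we prove convergence to the canonical measure, jointly with the
space-time set of occupied sites. This gives exact asymptotics for the
probabilities of surviving for a long time and of travelling a long distance.
The planar limit theorems for the finite range voter model and for the spatial
Lambda-Fleming-Viot process are special cases.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to prove that, in two dimensions, convergence of a rare
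neutral type to super-Brownian motion (SBM) does not depend on any exact
solvability of the model. Such convergence was established for the voter model by
Cox, Durrett and Perkins \cite{CDP}. Cox and Perkins \cite{CP20} proved it for the
spatial Lambda-Fleming-Viot (SLFV) process of \cite{BEV} with a fixed impact
factor, after Chetwynd-Diggle and Etheridge \cite{CDE} had treated vanishing
impact factors. In both models the ancestral lineages form an autonomous system of
coalescing walks, and the proofs are calculations with this dual. The dual is lost
as soon as the rate of reproduction depends on the local frequencies of the types.
We replace it by two conservation laws.

Dimension two is critical for these models, and rigorous results there have
stayed close to the solvable cases. For the voter model started from one mutant,
the survival probability and the conditional law of the population size were found
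in \cite{Saw,BG}, convergence to the canonical measure of SBM in \cite{BCL}, and
convergence of the range in \cite{HP}. The limit theorems for nonlinear planar
systems in \cite{CP08,CMP,CP23} concern rates which differ from voter rates by
$O((\log N)^3/N)$ on the time scale $N$. Much more is expected. Dornic, Chat\'e,
Chave and Hinrichsen \cite{DCCH} conjectured that planar rules with two traps which
conserve the mean magnetization behave like the voter model. In their simulations
the amount of interface at large times is fixed by the diffusion constant alone.
We prove a rare-type form of this prediction for all systems of gradient type,
however far they are from the voter model.

We begin with the models. Let $Q_z=z+[0,1)^2$, $z\in\Z^2$, be the unit
\emph{cells}. A \emph{configuration} $w$ gives the local frequency of type $1$. In
the \emph{continuum setting} it is a Borel function $w:\R^2\to[0,1]$, defined up to
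null sets. In the \emph{lattice setting} it is required to be constant on cells,
with values in a fixed Borel set $\mathsf E$, where
$\{0,1\}\subset\mathsf E\subset[0,1]$. We call $w$ \emph{finite} if it has bounded
support. We identify a function $f$ with the measure $f(x)dx$, write
$f(\phi)=\int f\phi\,dx$, and put $m_z=m_z(w)=w(Q_z)$.

Fix an integer $k\ge1$ and let $\Lambda_z$ be the union of the cells $Q_y$ with
$|y-z|_\infty\le k$. The process $w_t$ makes the transitions
\[
w\to w+v\quad\text{at rate }\kappa_z(w,dv),\qquad z\in\Z^2 .
\]
Here $\kappa_z(w,\cdot)$ is carried by the nonzero $v$ which vanish off $\Lambda_z$
and for which $w+v$ is a configuration. It depends only on the restriction of $w$
to $\Lambda_z$, its total mass is uniformly bounded, and $\kappa_z$ is the translate
of $\kappa_0$ by $z$. Define
\[
d_z(w)=\int v\,\kappa_z(w,dv),\qquad
n_z(w)=\int v(\1)^2\,\kappa_z(w,dv),\qquad
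\bar n_z(w)=\int \|v\|_1^2\,\kappa_z(w,dv).
\]
For finite $w$, the function $D(w)=\sum_zd_z(w)$ is the drift.
{\bf Throughout the paper we assume that there is a constant $C$ for which the
following hold.}
\begin{itemize}
\item[(H1)] $\bar n_z(w)\le C\,w(\Lambda_z)\,(1-w)(\Lambda_z)$ and
$\|d_z(w)-d_z(w')\|_1\le C\int_{\Lambda_z}|w-w'|$.
\item[(H2)] $m_z(1-m_y)\le C\sum_{|x-z|_\infty\le k}n_x$ whenever $|y-z|\le1$.
\item[(H3)] $D(w)(\phi)=0$ for all finite $w$ and all affine functions $\phi$.
\end{itemize}
If $\mathsf E=\{0,1\}$, then (H1) says only that the two constant configurations
are traps, and (H2) says that near any two unlike neighbours there is a possible
move which changes the number of $1$'s. Condition (H3) says that the mass
$M_t=w_t(\1)$ and the first moment $\int xw_t(x)dx$ are martingales. The first of
these requirements is neutrality. The second is the analogue of the gradient
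condition in the theory of hydrodynamic limits \cite{Spo}.

Let $\MF$ be the space of finite measures on $\R^2$ with the weak topology, and
give $\cD=D([0,\infty),\MF)$ the Skorokhod topology. For a positive definite matrix
$a$ let $\cA=\frac12\sum a_{ij}\partial_i\partial_j$. By SBM$(X_0,a,b)$ we mean the
continuous $\MF$-valued process, unique in law, such that for all
$\phi\in C_b^\infty(\R^2)$,
\begin{equation}\label{e:MP}
X_t(\phi)-X_0(\phi)-\int_0^tX_s(\cA\phi)\,ds
\quad\text{is a local martingale with square function}\quad
b\int_0^tX_s(\phi^2)\,ds
\end{equation}
(see \cite[Section II.5]{P02} and \cite[Theorem A.1]{CDP}). For $N\ge3$ let
$w^{(N)}$ be a copy of our process with a finite deterministic initial state, and set
\begin{equation}\label{e:XN}
N'=\frac N{\log N},\qquad \phi_N(x)=\phi(x/\sqrt N),\qquad
X^N_t(\phi)=\frac1{N'}\,w^{(N)}_{Nt}(\phi_N).
\end{equation}
The dynamics do not depend on $N$. Our point of departure is the following result.

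\setcounter{theorem}{-1}
\begin{theorem}[\cite{CP20}, the case $d=2$]\label{t:CP}
For the SLFV process with radius $r$ and impact factor $\rho$, if $X^N_0\to X_0$
in $\MF$, then $X^N$ converges weakly in $\cD$ to
{\rm SBM}$(X_0,\frac12\pi\rho r^4\,\Id,\rho^2\pi^2r^4\gamma_e)$. Here
$\gamma_e/\log t$ is the asymptotic probability that two lineages, started from
independent uniform points in a disc of radius $r$, have not coalesced by time $t$.
\end{theorem}

In general there are no lineages, so the parameters of the limit must be read off
from the forward dynamics.

\begin{proposition}\label{p:a}
The limits $a_{ij}=\lim_{L\to\infty}L^{-2}D(1_{[0,L)^2})(x_ix_j)$, taken along the
integers, exist, and the matrix $a$ is positive definite.
\end{proposition}

From now on $a$ is this matrix and
\begin{equation}\label{e:b}
b=4\pi\sqrt{\det a}.
\end{equation}

\begin{theorem}\label{t:main}
Assume {\rm(H1)--(H3)}. If $X^N_0\to X_0$ in $\MF$, then $X^N$ converges weakly in
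$\cD$ to {\rm SBM}$(X_0,a,b)$ as $N\to\infty$.
\end{theorem}

The limit is thus determined by the drift. The strength and form of the
microscopic noise leave no trace in the branching rate.

Our second theorem follows a single mutation. Fix a finite $w_0$ with mass $M_0>0$
and take $w^{(N)}=w$ in \eqref{e:XN}. Fix also $\theta\in(0,1)$, and define the
occupied set, its duration and its radius by
\[
\cO=\{(t,z)\in[0,\infty)\times\Z^2:m_z(w_t)\ge\theta\},\qquad
S=\sup_{(t,z)\in\cO}t,\qquad R=\sup_{(t,z)\in\cO}|z|,
\]
with $\sup\emptyset=0$. If $\mathsf E=\{0,1\}$, then $S$ is the extinction time.
Let $G^N$ be the closure of $\{(0,0)\}\cup\{(t/N,z/\sqrt N):(t,z)\in\cO\}$. We will
see that it is a.s.\ compact. On $\R\times\R^2$ we use the metric defined by
$\|(t,x)\|=(t^2+|x|^4)^{1/4}$, with open balls $B(y,L)$. Let $\cK$ be the space of
nonempty compact subsets of $\R\times\R^2$ with the Hausdorff metric, and put
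$\|G\|=\sup_{y\in G}\|y\|$. Finally, let $\NN_0$ be the canonical measure of SBM
with parameters $(a,b)$, which is the intensity of the clusters issuing from the
origin. Under $\NN_0$, let $G$ be the closed support of $dt\,X_t(dx)$, and let $S$
and $R$ be its duration and radius.

\begin{theorem}\label{t:single}
Assume {\rm(H1)--(H3)}. If $\Phi:\cD\times\cK\to\R$ is bounded and continuous, and
vanishes on $\{\|G\|\le\vep\}$ for some $\vep>0$, then
\[
\lim_{N\to\infty}N'\,E\big[\Phi(X^N,G^N)\big]=M_0\,\NN_0\big[\Phi(X,G)\big].
\]
\end{theorem}

\begin{corollary}\label{c:single}
{\rm(a)} As $t\to\infty$,
\[
P(S>t)\sim\frac{M_0}{2\pi\sqrt{\det a}}\,\frac{\log t}{t}.
\]
{\rm(b)} The law of $(X^N,G^N)$ given $S>N$ converges to that of $(X,G)$ under
$\NN_0(\,\cdot\mid S>1)$. In particular, given $S>t$, the law of $M_t(\log t)/t$
converges to the exponential law with mean $2\pi\sqrt{\det a}$.

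\noindent{\rm(c)} As $L\to\infty$, $P(R>L)\sim2M_0\NN_0(R>1)L^{-2}\log L$. If $a$ is
a multiple of the identity, this reads
\begin{equation}\label{e:onearm}
P(R>L)\sim M_0\,\frac{V(0)}{2\pi}\,\frac{\log L}{L^2},
\end{equation}
where $V$ is the positive solution of $\Delta V=V^2$ in the unit disc with infinite
boundary values.
\end{corollary}

No parameter of the dynamics appears in \eqref{e:onearm}.

The hypotheses hold for every voter model with an irreducible mean zero kernel of
finite range, and they are preserved when mechanisms are superposed. Here are two
nonlinear families.

\begin{example}[SLFV with frequency-dependent event rates]\label{x:slfv}
Let $B_r(x)$ be the disc with centre $x$ and radius $r$, let $\rho\in(0,1]$, and let
$q:[0,1]\to(0,\infty)$ be any Lipschitz function. Measure the frequency near $x$ by
\[
f(x)=\frac2{\pi r^4}\int_{B_r(x)}(r^2-|y-x|^2)\,w(y)\,dy .
\]
Events with centre $x$ occur at rate $q(f(x))\,dx$. At an event a parental type
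$\alpha\in\{0,1\}$ is drawn, with mean equal to the average of $w$ over $B_r(x)$,
and $w$ is replaced by $(1-\rho)w+\rho\alpha$ on $B_r(x)$. Let $\kappa_z$ consist of
the events with centre in $Q_z$. Then
\[
n_z=\bar n_z=\rho^2\int_{Q_z}q(f(x))\,w(B_r(x))\,(1-w)(B_r(x))\,dx,
\]
and (H1) is clear. For (H2), cut the cells into equal squares of side at most $r/3$.
If $P\subset Q_z$ and $P'$ are equal or adjacent squares, then $P\cup P'\subset B_r(x)$
for all $x\in P$, so $w(P)(1-w)(P')\le Cn_z$. Now apply \eqref{e:chain} below along
paths of squares. An event at $x$ preserves mass in the mean, and its mean effect on
the first moment is $-\rho\int_{B_r(x)}(y-x)w(y)dy=-\frac14\pi\rho r^4\,\nabla f(x)$.
Since $\int q(f)\nabla f\,dx=0$, (H3) holds. An integration by parts gives
\[
a=\tfrac12\pi\rho r^4\Big(\int_0^1q(u)\,du\Big)\Id .
\]
Although the type is rare, it is the average of $q$ that matters, and not $q(0)$.

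With $q\equiv1$ we recover Theorem~\ref{t:CP} and find that
$\gamma_e=2/\rho$.\footnote{This value refers to the lineages obtained by tracing
back through the events. When one of two nearby lineages jumps alone, the centre of
the event is weighted by $1-\rho$ on the overlap of their discs. The two-particle
rates displayed in the 2019 arXiv version of \cite{CP20} take this centre to be
uniform. We make no use of those rates.} Superposition also allows random impact
factors and bounded random radii, a case raised in \cite{CP20}.
\end{example}

\begin{example}[Nonlinear voter models]
Let $\mathsf E=\{0,1\}$, fix an integer $\ell\ge1$, and let $\alpha,\beta$ be any
positive functions on $\{1,\dots,\ell\}$. An edge of $\Z^2$ with unlike ends
separates a run of $1$'s from a run of $0$'s on the lattice line through it. Let $i$
and $j$ be the lengths of these runs, capped at $\ell$, and let each end of the edge
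convert the other at rate $\alpha(i)+\beta(j)$. Conditions (H1) and (H2) and
neutrality are immediate. The two ends of a finite run make opposite contributions
to the drift of the first moment, and so do the two infinite runs on a line. Hence
(H3) holds, and $a=2(\alpha(\ell)+\beta(\ell))\Id$. These systems are in general not
monotone, and their moment equations do not close.
\end{example}

As in \cite{CDP,CP20}, the main task is to identify the square function. One must
show that the noise $I=\sum_zn_z$ can be replaced by $bM/\log N$ in time integrals.
We do this by applying the generator to $\iint g(x-y)w(x)w(y)\,dx\,dy$, where $g$ is
the Green function of $\cA$ truncated at scale $\sqrt N$. The noise contributes about
$g(0)I\approx(2/b)(\log N)I$. The drift contributes about $-2\int w^2$, which is close
to $-2M$ because $w$ is mostly near $0$ or $1$. The two terms must balance, and this
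gives \eqref{e:b}. The difficulty is that the drift is nonlinear. Section~\ref{s:mart}
shows that its nonlinear part is a second derivative of a quantity of size $I$. As
$\nabla^2g$ has $L^1$ norm of order $\log N$, the obvious bound on the resulting error
is as large as the main terms. In Section~\ref{s:two} an $L^2$ estimate reduces it to
$O(\sqrt{IM})$, which is negligible. The same calculation yields the moment bounds of
Section~\ref{s:mom}. Applied at all scales at once, it yields the hitting estimate of
Section~\ref{s:hit}, which does the work done by ancestral paths in \cite{HP}. The
theorems are proved in Section~\ref{s:proofs}, subject to a result on the square
function proved in Section~\ref{s:sq}. Proposition~\ref{p:a} is proved in the Appendix.

Several ingredients have precedents. Quadratic functionals built from Green functions
are a familiar tool in hydrodynamic limits; see for example \cite{Var}. The singular
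test function of Section~\ref{s:hit} is modelled on the solutions with boundary
blow-up used for SBM in \cite{Isc,DIP}. That renormalization erases the form of the
resampling noise was shown for hierarchical models in \cite{BCGH}.

The first moment condition in (H3) is a real restriction. Most of the rules
simulated in \cite{DCCH} do not satisfy it, and we prove nothing about them. It would
be interesting to replace it by invariance under the symmetries of the lattice.

\medskip\noindent{\bf Constants.} The letters $C$ and $c$ stand for positive constants
which may vary from one occurrence to the next. They, and the constants implicit in
$O(\cdot)$, may depend on the kernel $\kappa$. Any further dependence is indicated.

\section{Martingale characterization}\label{s:mart}

For $U\subset\R^2$ and a function $f$, write
\[
M(U)=\sum_{z\in U}m_z,\qquad I(U)=\sum_{z\in U}n_z,\qquad I(f)=\sum_zf(z)n_z,\qquad
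[f]_z=\sup_{|x-z|_\infty\le6k}|f(x)|.
\]
We abbreviate $M(\R^2)$ and $I(\R^2)$ to $M$ and $I$. A subscript $t$ means that the
configuration is $w_t$.

By (H1), $\kappa_z(w,\cdot)=0$ if $w$ vanishes on $\Lambda_z$. Starting from a finite
state, the total jump rate and the radius of the support therefore grow at most
linearly in the number of jumps made. So the process does not explode, and the number
of jumps in a bounded time interval has all moments. Let
\[
\cL F(w)=\sum_z\int\big(F(w+v)-F(w)\big)\kappa_z(w,dv).
\]
Every functional $F(t,w)$ used below is, together with $\partial_tF$, bounded by a
polynomial in the radius of the support, locally uniformly in $t$. Hence
$F(t,w_t)-\int_0^t(\partial_s+\cL)F(s,w_s)ds$ is a square integrable martingale
(Dynkin's formula). In particular,
\begin{equation}\label{e:semi}
w_t(\phi)=w_0(\phi)+\int_0^tD(w_s)(\phi)\,ds+Z_t(\phi),\qquad
\langle Z(\phi)\rangle_t=\int_0^t\Gamma(w_s,\phi)\,ds,
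\end{equation}
where $Z(\phi)$ is a martingale and $\Gamma(w,\phi)=\sum_z\int v(\phi)^2\kappa_z(w,dv)$.
By (H3), $M_t$ is a martingale with bounded jumps and square function $\int_0^tI_sds$.

For $u_0,\dots,u_j\in[0,1]$ with $j\ge1$, a union bound for independent Bernoulli
variables gives
\begin{equation}\label{e:chain}
u_0(1-u_j)\le\sum_{i<j}u_i(1-u_{i+1}).
\end{equation}
Together with (H1) and (H2), this shows that
\begin{gather}
m_z(1-m_y)\le C\sum_{|x-z|_\infty\le3k}n_x\quad\text{if }|y-z|_\infty\le2k,\label{e:het}\\
n_z\le\bar n_z\le Cw(\Lambda_z),\qquad
\bar n_z\le C\sum_{|x-z|_\infty\le4k}n_x.\label{e:nbar}
\end{gather}

\begin{lemma}\label{l:drift}
The limits in Proposition~\ref{p:a} exist. For finite $w$ and smooth $\phi$,
\begin{align}
|D(w)(\phi)|&\le C\sum_zm_z[\nabla^2\phi]_z,\label{e:D1}\\
|D(w)(\phi)-w(\cA\phi)|&\le C\sum_z\big(n_z[\nabla^2\phi]_z+m_z[\nabla^3\phi]_z\big),\label{e:D2}\\
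\big|\Gamma(w,\phi)^{1/2}-I(\phi^2)^{1/2}\big|^2&\le
C\min\Big(\sum_zn_z[\nabla\phi]_z^2,\ \sum_zm_z[\nabla\phi]_z^2\Big).\label{e:Gam}
\end{align}
\end{lemma}

\begin{proof}
We build $w$ one cell at a time. Order $\Z^2$ lexicographically. Let $w^{\le z}$ equal
$w$ on the cells $Q_y$ with $y\le z$ and $0$ elsewhere, and define $w^{<z}$ likewise.
For any configuration $w$ put
\[
\Delta_z(w)=\sum_{|y-z|_\infty\le k}\big(d_y(w^{\le z})-d_y(w^{<z})\big).
\]
This function is supported on the cells within $\ell^\infty$ distance $2k$ of $z$, and
depends only on the values of $w$ there. If $w$ is finite, then
$\Delta_z(w)=D(w^{\le z})-D(w^{<z})$, and so $D(w)=\sum_z\Delta_z(w)$. By (H3),
$\Delta_z(w)$ annihilates affine functions for finite $w$, and hence for all $w$ by
locality. By (H1), $\|\Delta_z(w)\|_1\le Cm_z$. Taylor's formula now gives \eqref{e:D1}.

Let $e_z=\sum_{|y-z|_\infty\le2k}(1-m_y)$. By (H1) again,
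$\|\Delta_z(w)-\Delta_z(\1)\|_1\le Ce_z$. Since $m_z+e_z\ge1$, it follows that
\[
\|\Delta_z(w)-m_z\Delta_z(\1)\|_1\le C\min(m_z,e_z)\le2Cm_ze_z .
\]
By \eqref{e:het} and Taylor's formula,
\[
\Big|D(w)(\phi)-\sum_zm_z\Delta_z(\1)(\phi)\Big|\le C\sum_zn_z[\nabla^2\phi]_z .
\]
Set $a_{ij}=\Delta_0(\1)(x_ix_j)$. As $\Delta_z(\1)$ is a translate of $\Delta_0(\1)$,
both $m_z\Delta_z(\1)(\phi)$ and $\int_{Q_z}w\,\cA\phi\,dx$ are equal to
$m_z\cA\phi(z)+O(m_z[\nabla^3\phi]_z)$. This proves \eqref{e:D2} for this matrix $a$.
Taking $\phi=x_ix_j$ and $w=1_{[0,L)^2}$, for which $I=O(L)$, we see that $a$ is the
limit in Proposition~\ref{p:a}.

By Minkowski's inequality, the left side of \eqref{e:Gam} is at most
\[
\sum_z\int v(\phi-\phi(z))^2\kappa_z(w,dv)\le C\sum_z\bar n_z\sup_{\Lambda_z}|\nabla\phi|^2,
\]
and \eqref{e:nbar} completes the proof.
\end{proof}

\section{The two point functional}\label{s:two}

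Let $p_t$ be the centred Gaussian density with covariance $ta$. For $T\ge2$ let
$g=\int_1^Tp_t\,dt$. Then
\begin{equation}\label{e:g}
\cA g=p_T-p_1,\qquad g(0)=\frac2b\log T,\qquad|\nabla g|\le C,\qquad
0\le\hat g(\xi)\le C\min(T,|\xi|^{-2})e^{-c|\xi|^2}.
\end{equation}
A \emph{cutoff at scale $\lambda$} is a smooth function $\chi(t,x)$, not necessarily of
compact support, such that $|\nabla^j\chi|\le C_0\lambda^{-j}$ for $0\le j\le5$ and
$|\partial_t\chi|\le C_0\lambda^{-2}$. Constants in this section may depend on $C_0$.
Writing $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R^2)$, define
\[
u=\chi(t,\cdot)w,\qquad\psi=g*u,\qquad F(t,w)=\langle u,\psi\rangle .
\]
Since $\hat g\ge0$ and $|p_s*u|\le C\min(1,M/s)$,
\begin{equation}\label{e:Fbd}
0\le F\le CM\|\psi\|_\infty,\qquad\|\psi\|_\infty\le CM\log(e+T/M).
\end{equation}
The following deterministic estimate is the basis of everything that follows.

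\begin{proposition}\label{p:two}
Let $0<\eta\le1$ and $T=\eta^2\lambda^2\ge2$, and let $\chi$ be a cutoff at scale
$\lambda$. If $U$ contains all points within distance $10k$ of the support of
$\chi(t,\cdot)$, then for every finite $w$,
\[
\Big|(\partial_t+\cL)F-\frac2b(\log T)\,I(\chi^2)+2w(\chi^2)\Big|
\le C\Big(\eta M(U)+\frac{I(U)}\eta+\frac{M(U)^2}T\Big).
\]
\end{proposition}

\begin{proof}
In this proof $M$ and $I$, without an argument, stand for $M(U)$ and $I(U)$. Expanding
the quadratic form, we have
\begin{equation}\label{e:LF}
(\partial_t+\cL)F=2\langle w\,\partial_t\chi,\psi\rangle+2D(w)(\chi\psi)
+\sum_z\int\langle\chi v,g*(\chi v)\rangle\,\kappa_z(w,dv).
\end{equation}
For $x,y\in\Lambda_z$, the difference $\chi(x)\chi(y)g(x-y)-\chi(z)^2g(0)$ is bounded
by $C(1+\lambda^{-1}\log T)\le C$, and it vanishes unless $\Lambda_z$ meets the support
of $\chi$. By \eqref{e:nbar}, the last sum in \eqref{e:LF} is therefore
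\begin{equation}\label{e:noise}
g(0)I(\chi^2)+O(I).
\end{equation}

Next we bound the roughness of $u$. Let $h^2=\int\min(1,|\xi|^2)|\hat u(\xi)|^2d\xi$. We have
\[
(u(x)-u(y))^2\le2\chi(x)^2\big[w(x)(1-w(y))+w(y)(1-w(x))\big]+2w(y)(\chi(x)-\chi(y))^2.
\]
Since $\int_{|y|\le1}|1-e^{iy\cdot\xi}|^2dy\ge c\min(1,|\xi|^2)$, Plancherel's theorem
and \eqref{e:het} give
\begin{equation}\label{e:h}
h^2\le C\iint_{|x-y|\le1}(u(x)-u(y))^2\,dx\,dy\le C(I+\lambda^{-2}M).
\end{equation}
Also $h^2\le C\|u\|_2^2\le CM$. By Jensen's inequality on each cell and (H2),
$\int\chi^2w(1-w)\le CI$. As $0\le1-\hat p_1(\xi)\le C\min(1,|\xi|^2)$, we obtain
\begin{equation}\label{e:p1}
w(\chi^2)-\langle u,p_1*u\rangle=\int\chi^2w(1-w)+\langle u,u-p_1*u\rangle
=O(I+\lambda^{-2}M).
\end{equation}

We turn to the drift. By Plancherel's theorem and \eqref{e:g},
\begin{equation}\label{e:psi}
\|\nabla^j\psi\|_2\le CT^{1-j/2}M^{1/2}\quad(j=0,1,2),\qquad
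\|\nabla^j\psi\|_2\le Ch\quad(j=3,4,5).
\end{equation}
Put $\phi=\chi\psi$. The Sobolev inequality on squares gives
$\sum_z[f]_z^2\le C\sum_{j\le2}\|\nabla^jf\|_2^2$. Using Leibniz's rule, $T\le\lambda^2$,
\eqref{e:psi} and our two bounds on $h$, we deduce that
\[
\sum_z[\nabla^2\phi]_z^2\le CM,\qquad
\sum_z[\nabla^3\phi]_z^2\le C(h^2+\lambda^{-2}M)\le C(I+\lambda^{-2}M).
\]
Only $z\in U$ contribute to these sums. Moreover $n_z^2\le Cn_z$ and $m_z^2\le m_z$. So
\eqref{e:D2} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{e:riesz}
D(w)(\phi)=w(\cA\phi)+O\big(\sqrt{IM}+\lambda^{-1}M\big).
\end{equation}
The function $\cA\phi-\chi\cA\psi$ vanishes off the support of $\chi$ and is bounded by
$C(\lambda^{-1}|\nabla\psi|+\lambda^{-2}|\psi|)$. By \eqref{e:psi} and \eqref{e:g},
\begin{equation}\label{e:comm}
w(\cA\phi)=\langle u,p_T*u\rangle-\langle u,p_1*u\rangle+O(\eta M).
\end{equation}
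In the same way $\langle w\,\partial_t\chi,\psi\rangle=O(\eta^2M)$, and clearly
$|\langle u,p_T*u\rangle|\le CM^2/T$. Substitute \eqref{e:noise}, \eqref{e:riesz},
\eqref{e:comm} and \eqref{e:p1} into \eqref{e:LF}. The result follows because
$\lambda^{-1}\le\eta$ and $\sqrt{IM}\le\eta M+I/\eta$.
\end{proof}

\section{Basic moment bounds}\label{s:mom}

Let $\tau_K=\inf\{t:M_t\ge K\}$.

\begin{lemma}\label{l:mom}
If $K\ge\max(M_0,2)$ and $\tau=\tau_K$, then
\begin{gather}
E\int_0^\tau I_s\,ds\le CM_0K,\qquad E\int_0^\tau M_s\,ds\le CM_0K\log K,\label{e:occ}\\
\frac{M_0}{K+C}\le P(\tau<\infty)\le\frac{M_0}K,\label{e:ruin}\\
E\big[K\tau+w_\tau(|x|^2);\,\tau<\infty\big]\le w_0(|x|^2)+CM_0K\log K.\label{e:where}
\end{gather}
\end{lemma}

\begin{proof}
The martingale $M_{t\wedge\tau}$ is bounded by $K+C$, so its second moment is at most
$(K+C)M_0$. This gives the first bound in \eqref{e:occ}. Apply Proposition~\ref{p:two}
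with $\chi\equiv1$ and $T=K/\eta$, where $\eta$ is a sufficiently small constant. When
$M<K$ we have $M^2/T\le\eta M$, and so $\cL F\le C(\log K)I-M$. Since $F\ge0$ and
$F(w_0)\le g(0)M_0^2\le CM_0K\log K$, Dynkin's formula gives the second bound in
\eqref{e:occ}.

It follows that on $\{\tau=\infty\}$ the convergent martingale $M_t$ tends to $0$. Hence
$E[M_\tau;\tau<\infty]=M_0$, which implies \eqref{e:ruin}. By \eqref{e:D1}, the
nonnegative process $tM_t+w_t(|x|^2)$ has drift at most $CM_t$. Fatou's lemma and
\eqref{e:occ} give \eqref{e:where}.
\end{proof}

\section{Hitting probabilities}\label{s:hit}

Convergence of measures does not exclude a small amount of mass which travels very
far or survives very long. The next result does. It says that, to reach a ball, the
process must accumulate a macroscopic occupation time around it.

\begin{proposition}\label{p:hit}
There are constants $L_0$ and $C_\theta$ with the following property. Let $L\ge L_0$ and
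$y_0\in\R\times\R^2$, and suppose that $m_z(w_0)=0$ whenever $(0,z)\in B(y_0,4L)$. Then
for every stopping time $\tau\le\infty$,
\[
P\big(\exists\,(t,z)\in\cO\cap B(y_0,L)\text{ with }t\le\tau\big)
\le C_\theta\frac{\log L}{L^4}\,E\int_0^\tau\sum_zm_z(w_t)1_{B(y_0,4L)}(t,z)\,dt .
\]
\end{proposition}

\begin{proof}
We will choose a small $\eta$, a large $K\ge1$ and a large $L_0$, in that order. The
constants $C,c$ below depend on none of them. For $y\in\R\times\R^2$ put
\[
s(y)=\|y-y_0\|,\qquad\ell(y)=L_0+(s(y)-L)^+,\qquad\omega=\ell^{-2}\log\ell .
\]
The function $\ell$ is $1$-Lipschitz for $\|\cdot\|$. Thus, for large $L_0$, both $\ell$
and $\omega$ change by at most a bounded factor over distances up to $10k$.

There is a smooth $\phi\ge0$, vanishing on $\{s\ge3L\}$, such that
\begin{equation}\label{e:phi}
\phi\ge cK\omega\ \text{ on }\{s\le5L/2\},\qquad
\phi+\ell|\nabla\phi|+\ell^2|\nabla^2\phi|+\ell^2|\partial_t\phi|\le CK\omega .
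\end{equation}
To construct it, smooth the corner of $\ell$, as a function of $s$, on $[L,L+L_0]$.
Substitute the result in $K\omega$, and multiply by a smooth function of $s/L$ which is
$1$ on $[0,5/2]$ and $0$ on $[3,\infty)$. The derivative bounds hold because $\phi$ is
constant on $\{s\le L\}$, while on $\{L\le s\le3L\}$ we have $\ell\le3L$, $|\nabla s|\le C$
and $|\nabla^2s|+|\partial_ts|\le C/L$.

Let $Y_t=w_t(\phi(t,\cdot))$, so that $Y_0=0$. If $(t,z)\in\cO\cap B(y_0,L)$, then
$Y_t\ge\vep_0:=c\theta KL_0^{-2}\log L_0$. We take $L_0$ so large that $K\omega\le1$,
$\vep_0\le1$, and the jumps of $Y$ are at most $1$. Choose $t_1>0$ with
$B(y_0,4L)\subset\{t<t_1\}$, and let
\[
\sigma=\tau\wedge t_1\wedge\inf\{t:Y_t\ge\vep_0\}.
\]
Then $0\le Y\le2$ on $[0,\sigma]$, and the event in the statement implies
$Y_\sigma\ge\vep_0$. Define finite measures on space-time by
\[
\mu(f)=E\int_0^\sigma\sum_zm_z(w_t)f(t,z)\,dt,\qquad
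\nu(f)=E\int_0^\sigma\sum_zn_z(w_t)f(t,z)\,dt,
\]
and set
\[
J_1=\int_{\{s\le5L/4\}}\frac\omega{\ell^2}\,d\mu,\qquad
J_2=\int_{\{5L/4<s<4L\}}\frac\omega{\ell^2}\,d\mu,\qquad
J_3=\int_{\{s\le2L\}}\omega^2\,d\nu .
\]
The drift of $4Y-Y^2$ is $(4-2Y)\big(w(\partial_t\phi)+D(w)(\phi)\big)-\Gamma(w,\phi)$.
By \eqref{e:Gam},
\[
\Gamma(w,\phi)\ge\tfrac12I(\phi^2)-C\sum_zm_z[\nabla\phi]_z^2 .
\]
Using \eqref{e:D1}, \eqref{e:phi} and $K\omega\le1$, we conclude that
\begin{equation}\label{e:super}
2\vep_0P(Y_\sigma\ge\vep_0)\le E[4Y_\sigma-Y_\sigma^2]\le CK(J_1+J_2)-cK^2J_3 .
\end{equation}

We claim that
\begin{equation}\label{e:cacc}
J_1\le CJ_3+J_2 .
\end{equation}
Fix $y$ with $s(y)\le3L/2$ and let $\lambda=\lambda(y)=\ell(y)/10$. The ball
$B(y,3\lambda)$ is contained in $\{s\le2L\}$, and on it $\ell/\ell(y)\in[0.7,1.3]$. Let
$\chi$ be a fixed smooth function of $\|\cdot-y\|/\lambda$ which is $1$ on
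$B(y,3\lambda/2)$ and $0$ off $B(y,2\lambda)$. This is a cutoff at scale $\lambda$ with an
absolute constant $C_0$. For large $L_0$ we may apply Proposition~\ref{p:two}, with $U$
the time $t$ section of $B(y,3\lambda)$. For $t<\sigma$ we have $Y_t<1$, so
$M_t(U)\le C/\omega(y)\le C\lambda^2/\log L_0$. If $\log L_0\ge\eta^{-3}$, it follows that
$M_t(U)^2/T\le C\eta M_t(U)$, and also that $\eta^{-1}\le\log\ell(y)$. Since $F(0,w_0)=0$
and $F\ge0$, Dynkin's formula at time $\sigma$ gives
\[
\mu(B(y,\lambda))\le C\log\ell(y)\,\nu(B(y,3\lambda))+C\eta\,\mu(B(y,3\lambda)).
\]
Multiply by $\omega(y)\ell(y)^{-6}$ and integrate over $\{s(y)\le3L/2\}$ with respect to
Lebesgue measure. For any point $y'$, the set of $y$ with $y'\in B(y,3\lambda(y))$ has
volume at most $C\ell(y')^4$. If $s(y')\le5L/4$, then every $y\in B(y',\ell(y')/11)$
satisfies $s(y)\le3L/2$ and $y'\in B(y,\lambda(y))$, and this ball has volume $c\ell(y')^4$.
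Fubini's theorem therefore gives $J_1\le CJ_3+C\eta(J_1+J_2)$. Choosing $\eta$ with
$C\eta\le1/2$ proves \eqref{e:cacc}.

Insert \eqref{e:cacc} in \eqref{e:super}, and choose $K$ so large that the coefficient of
$J_3$ is negative. We get $P(Y_\sigma\ge\vep_0)\le CKJ_2/\vep_0$. This is the result, since
$\omega\ell^{-2}\le CL^{-4}\log L$ on the domain of integration of $J_2$.
\end{proof}

\begin{corollary}\label{c:tail}
For all sufficiently large $L$, depending on $w_0$,
\[
P(\cO\not\subset B(0,L))\le C_\theta M_0L^{-2}\log L.
\]
In particular, $G^N$ is a.s.\ compact.
\end{corollary}

\begin{proof}
Cover the shell $\{L\le\|y\|\le2L\}$ by a bounded number of balls of radius $L/8$ centred
in it. The concentric balls of radius $L/2$ avoid the initial support. Each has expected
occupation time at most $M_0L^2$, because $EM_t=M_0$. Apply Proposition~\ref{p:hit} with
$\tau=\infty$, and sum over dyadic shells.
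\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Let $Z^N_t(\phi)=Z_{Nt}(\phi_N)/N'$ be the martingale part of $X^N_t(\phi)$, and let
$T^N_H=\inf\{t:X^N_t(\1)\ge H\}$. The square function is identified by the following
result, which is proved in Section~\ref{s:sq}.

\begin{proposition}\label{p:sq}
If $\phi\in C_b^\infty(\R^2)$, $t_0>0$ and $H>\sup_NX^N_0(\1)$, then
\[
\lim_{N\to\infty}E\Big[\sup_{t\le t_0\wedge T^N_H}
\Big|\langle Z^N(\phi)\rangle_t-b\int_0^tX^N_s(\phi^2)\,ds\Big|\Big]=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Constants here may depend on $\phi$, $t_0$ and $H$. By \eqref{e:semi},
$X^N_t(\phi)=X^N_0(\phi)+D^N_t(\phi)+Z^N_t(\phi)$, where the drift term satisfies
$|\frac d{dt}D^N_t(\phi)|\le CX^N_t(\1)$ by \eqref{e:D1}. By \eqref{e:D2}, and
\eqref{e:occ} with $K=HN'$,
\begin{equation}\label{e:driftlim}
E\Big[\sup_{t\le t_0\wedge T^N_H}\Big|D^N_t(\phi)-\int_0^tX^N_s(\cA\phi)\,ds\Big|\Big]
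\le\frac C{N'}\Big(\frac{N'^2}N+\frac{NN'}{N^{3/2}}\Big)\to0 .
\end{equation}
Since $P(T^N_H<\infty)\le X^N_0(\1)/H$, the processes $D^N(\phi)$ are $C$-tight, that is,
tight with continuous limits. By Proposition~\ref{p:sq}, so are the processes
$\langle Z^N(\phi)\rangle$. The jumps of $Z^N(\phi)$ are $O(1/N')$. By Theorem VI.4.13 and
Proposition VI.3.26 of \cite{JS}, $Z^N(\phi)$ is $C$-tight, and hence so is $X^N(\phi)$.

Next let $0\le\phi^L\le1$ be smooth, equal to $0$ for $|x|\le L$ and to $1$ for $|x|\ge2L$,
with $|\nabla^2\phi^L|\le CL^{-2}$. By \eqref{e:D1}, there is a $C_1$, independent of $L$,
such that $X^N_t(\phi^L)+C_1L^{-2}\int_0^tX^N_s(\1)ds$ is a nonnegative submartingale with
mean at most $X^N_0(\phi^L)+2C_1L^{-2}tX^N_0(\1)$. By Doob's inequality, for all $\vep>0$,
\[
\lim_{L\to\infty}\limsup_{N\to\infty}P\Big(\sup_{t\le t_0}X^N_t(\{|x|\ge2L\})>\vep\Big)=0 .
\]
This compact containment and the $C$-tightness of each $X^N(\phi)$ imply that $X^N$ is
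$C$-tight in $\cD$ \cite[Theorem II.4.1]{P02}.

Let $X$ be a subsequential limit, let $Y_t$ be the process in \eqref{e:MP}, and let $T_H$
be the first time that $X_t(\1)\ge H$. For all but countably many $H$, the functional $T_H$
is a.s.\ continuous at $X$. When stopped at $t_0\wedge T^N_H$, the martingales $Z^N(\phi)$
are uniformly bounded, and $Z^N(\phi)^2-\langle Z^N(\phi)\rangle$ is a martingale. By
\eqref{e:driftlim} and Proposition~\ref{p:sq}, these two stopped processes differ by $o(1)$
in $L^1$ from the stopped functionals $Y$ and $Y^2-b\int_0^\cdot X_s(\phi^2)ds$ evaluated at
$X^N$. The latter are uniformly bounded. We may therefore pass to the limit, and find that
$Y$ and $Y^2-b\int_0^\cdot X_s(\phi^2)ds$, stopped at $T_H$, are martingales in the
filtration of $X$. Letting $H\to\infty$ shows that $X$ solves \eqref{e:MP}.
\end{proof}

For Theorem~\ref{t:single} we need some standard properties of the canonical measures
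$\NN_x$, which are the translates of $\NN_0$ (see \cite[Sections II.7 and III.1]{P02},
\cite{Isc} and \cite[Section 1]{HP}). Write $X^*=\sup_tX_t(\1)$.
\begin{itemize}
\item[(N1)] Under $\NN_0$, $X$ is continuous, $X_0=0$, and $X_t\ne0$ exactly when $0<t<S$,
where $S>0$. The set $G$ is compact and contains $(0,0)$.
\item[(N2)] At positive times, SBM$(\mu,a,b)$ is the sum of the points of a Poisson process
with intensity $\int\NN_x\,\mu(dx)$.
\item[(N3)] $\NN_0(S>t)=2/(bt)$ and $\NN_0(X^*>\delta)=1/\delta$. Given $S>t$, $X_t(\1)$ is
exponential with mean $bt/2$. Also $\NN_0(R>L)=L^{-2}\NN_0(R>1)\in(0,\infty)$, and
$\NN_0(R>1)=\sigma^2V(0)/b$ if $a=\sigma^2\Id$.
\end{itemize}
Let $\QQ_N$ be $N'/M_0$ times the law of $(X^N,G^N)$. By the maximal inequality,
\begin{equation}\label{e:Qmass}
\QQ_N(X^*\ge\delta)\le1/\delta .
\end{equation}

\begin{lemma}\label{l:canon}
For each $\delta>0$, $\QQ_N(X\in\cdot\,,\,X^*>\delta)$ converges weakly on $\cD$ to
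$\NN_0(X\in\cdot\,,\,X^*>\delta)$.
\end{lemma}

\begin{proof}
Use a metric on $\cD$ which is dominated by the supremum over time of the total variation
distance. It is enough to show that $\QQ_N[\Phi(X)]\to\NN_0[\Phi(X)]$ whenever $\Phi$ is
bounded and Lipschitz and vanishes on $\{X^*\le\vep\}$ for some $\vep>0$. Indeed,
$\{X^*>\delta\}$ is open, so this gives the lower bound for open sets in the portmanteau
theorem, and \eqref{e:Qmass} and (N3) give the upper bound on the total masses.

Fix such a $\Phi$, and let $0<\gamma<\vep$ and $\tau=\tau_{\gamma N'}$. By \eqref{e:ruin},
$(N'/M_0)P(\tau<\infty)\to1/\gamma$. By \eqref{e:where}, the conditional laws of
$(\tau/N,X^N_{\tau/N})$ given $\tau<\infty$ are tight, and any limit $(s,\mu)$ satisfies
\begin{equation}\label{e:smu}
\mu(\1)=\gamma,\qquad E[s]\le C\gamma,\qquad E[\mu(|x|^2)]\le C\gamma^2 .
\end{equation}
Define the delayed path $(\vartheta_sX)_t=X_{(t-s)^+}$. The map $(s,X)\mapsto\vartheta_sX$
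is continuous wherever $X$ is a continuous path. On $\{\tau<\infty\}$, for large $N$, the
paths $X^N$ and $\vartheta_{\tau/N}(X^N_{\tau/N+\cdot})$ are within distance $3\gamma$, and
$\Phi$ vanishes at both unless $(X^N)^*>\vep$. On $\{\tau=\infty\}$ we have $\Phi(X^N)=0$.
Now apply \eqref{e:Qmass}, the strong Markov property at $\tau$, and Theorem~\ref{t:main}.
We see that every limit point of $\QQ_N[\Phi]$ is within $C_\Phi\gamma/\vep$ of
\[
E\big[\gamma^{-1}\mathbf E_\mu[\Phi(\vartheta_sX)]\big]
\]
for some random pair $(s,\mu)$ satisfying \eqref{e:smu}. Here $\mathbf E_\mu$ refers to
SBM$(\mu,a,b)$.

The expression inside the outer expectation is bounded by $\|\Phi\|_\infty/\vep$. By
\eqref{e:smu}, it remains to show that it tends to $\NN_0[\Phi]$ when $\gamma\to0$, $s\to0$
and $\mu/\gamma$ tends to the unit mass at the origin. In (N2), the number of clusters
whose mass exceeds $\vep$ at some time is Poisson with mean $\gamma/\vep$. On the other
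hand $\mathbf P_\mu(X^*>\vep)\le\gamma/\vep$. So, up to an event of probability
$O(\gamma^2)$, $\{X^*>\vep\}$ is the event that there is exactly one such cluster. This
cluster has law $\NN_0(\,\cdot\mid X^*>\vep)$, translated by a point with law $\mu/\gamma$.
The sum of the remaining clusters is independent of the large ones, and its maximal mass
tends to $0$ in probability. The required convergence follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:single}]
Constants here may depend on $\theta$. By Corollary~\ref{c:tail}, for $L>0$,
\begin{equation}\label{e:Gtight}
\limsup_N\QQ_N(\|G\|>L)\le CL^{-2}.
\end{equation}
Let $B=B(y,\varrho)$, where $0<\varrho\le\|y\|/8$. Choose a continuous $f$ with
$1_{B(y,5\varrho)}\le f\le1_{B(y,6\varrho)}$, and put $W_B=\int_0^\infty X_t(f(t,\cdot))dt$.
This is a continuous function on $\cD$. For large $N$, Proposition~\ref{p:hit} applies to
the unscaled version of $B$, which has radius $\varrho\sqrt N$. Taking
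$\tau=\tau_{2\delta N'}$ there and using \eqref{e:occ}, we obtain
\begin{equation}\label{e:small}
\limsup_N\QQ_N(G\cap B\ne\emptyset,\ X^*\le\delta)\le C_B\delta .
\end{equation}
Now take $\tau$ instead to be the first time at which the integral defining $W_B(X^N)$
exceeds $\gamma$. For large $N$ this gives
$\QQ_N(G\cap B\ne\emptyset,\,W_B\le\gamma)\le C_B\QQ_N[W_B\wedge\gamma]$. Split the last
integral according to whether $\tau_{\sqrt\gamma N'}$ is finite, and use \eqref{e:ruin} in
the first case and \eqref{e:occ} in the second. The result is
\begin{equation}\label{e:thin}
\limsup_N\QQ_N(G\cap B\ne\emptyset,\ W_B\le\gamma)\le C_B\sqrt\gamma .
\end{equation}

Fix $\delta>0$. By Lemma~\ref{l:canon} and \eqref{e:Gtight}, the restrictions of $\QQ_N$
to $\{X^*>\delta\}$ are tight on $\cD\times\cK$ along any sequence $N\to\infty$. Let $\QQ$
be a limit point, with coordinates $(X,G')$. Its first marginal is
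$\NN_0(\,\cdot\,,X^*>\delta)$. We show that $\QQ$-a.e.\ $G'$ equals the support $G$ of
$dt\,X_t(dx)$.

The set $\{G'\cap B\ne\emptyset,\,W_B<\gamma\}$ is open, so \eqref{e:thin} implies that
$\QQ(G'\cap B\ne\emptyset,\,W_B=0)=0$. Using all rational $y$ and $\varrho$, and recalling
that $(0,0)\in G$, we get $G'\subset G$.

For the reverse inclusion, fix $t_0$ and consider the continuous function
\[
\Psi(X,G')=\int_0^{t_0}\!\!\int\big(1\wedge\operatorname{dist}((t,x),G')\big)X_t(dx)\,dt .
\]
By (H2), the mass in unoccupied cells satisfies
\[
\sum_zm_z1\{m_z<\theta\}\le(1-\theta)^{-1}\sum_zm_z(1-m_z)\le CI .
\]
Hence \eqref{e:occ} and $EM_t=M_0$ give
$\QQ_N[\Psi;X^*<H]\le CH/\log N+Ct_0/\sqrt N\to0$ for each $H$. By \eqref{e:Qmass},
$\Psi=0$ $\QQ$-a.e. As $t_0$ is arbitrary, $G\subset G'$.

We have proved that $\QQ_N[\Phi;X^*>\delta]\to\NN_0[\Phi;X^*>\delta]$. Cover
$\{\vep\le\|y\|\le L\}$ by finitely many balls $B$ as above. Then \eqref{e:Gtight} and
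\eqref{e:small} show that
\[
\limsup_N\QQ_N(\|G\|>\vep,\ X^*\le\delta)\le CL^{-2}+C_{\vep,L}\delta .
\]
By (N1) and (N3), $\NN_0(\|G\|>\vep,\,X^*\le\delta)\to0$ as $\delta\to0$. Let
$\delta\to0$ and then $L\to\infty$ to finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:single}]
Duration and radius are continuous functions on $\cK$, and their values at $G^N$ are $S/N$
and $R/\sqrt N$. By (N3), $\NN_0(S=1)=\NN_0(R=1)=0$. Theorem~\ref{t:single} therefore
extends to bounded continuous functions multiplied by $1\{S>1\}$ or by $1\{R>1\}$. Take
$N=t$ for (a) and (b) and $N=L^2$ for (c), and use (N3) and \eqref{e:b}.
\end{proof}

\section{Analysis of the square function: Proof of Proposition~\ref{p:sq}}\label{s:sq}

Constants in this section may depend on $\phi$, $t_0$ and $H$, but not on $\eta$ or $N$. We
work with the unscaled process $w=w^{(N)}$ up to time $\sigma=N(t_0\wedge T^N_H)$, and take
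$N$ large. By \eqref{e:occ},
\begin{equation}\label{e:apriori}
\sup_{s\le\sigma}M_s\le CN',\qquad E\int_0^\sigma I_s\,ds\le CN'^2 .
\end{equation}
By \eqref{e:Gam}, $|\Gamma(w,\phi_N)-I(\phi_N^2)|\le CN^{-1/2}I$. So it suffices to prove
the proposition with $\langle Z^N(\phi)\rangle_t$ replaced by
\[
A^N_t=\frac1{N'^2}\int_0^{Nt}I_s(\phi_N^2)\,ds .
\]

Fix $\eta\in(0,1]$, and let $F$ be the two point functional with $\chi=\phi_N$,
$\lambda=\sqrt N$ and $T=\eta^2N$. By \eqref{e:Fbd} and \eqref{e:apriori}, up to time $\sigma$,
\[
\|\psi\|_\infty\le CN'\log\log N,\qquad0\le F\le CN'^2\log\log N .
\]
A jump $v$ changes $F$ by at most $C\|v\|_1(\|\psi\|_\infty+\log T)$. By \eqref{e:nbar} and
\eqref{e:apriori}, the martingale part of $F(w_{s\wedge\sigma})$ therefore has second moment
at most $CN'^4(\log\log N)^2$. Doob's inequality gives
\[
E\Big[\sup_{s\le\sigma}\Big|\int_0^s\cL F(w_{s'})\,ds'\Big|\Big]\le CN'^2\log\log N .
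\]
Now integrate the estimate of Proposition~\ref{p:two}, with $U=\R^2$, over $[0,Nt]$, and
divide by $NN'=N'^2\log N$. Using \eqref{e:apriori} for the three error terms, we find that
\[
E\Big[\sup_{t\le\sigma/N}\Big|\frac{\log T}{\log N}A^N_t-b\int_0^tX^N_s(\phi^2)\,ds\Big|\Big]
\le C\Big(\frac{\log\log N}{\log N}+\eta+\frac1{\eta\log N}+\frac1{\eta^2\log N}\Big).
\]
Here $\log T/\log N\to1$, and $E[A^N_{\sigma/N}]\le C$ by \eqref{e:apriori}. Letting
$N\to\infty$ and then $\eta\to0$ completes the proof.\qed

\section{Appendix: Proof of Proposition~\ref{p:a}}

The limits exist by Lemma~\ref{l:drift}, whose proof did not use positivity. It remains to
show that $e\cdot ae>0$ for each unit vector $e$. The idea is that a full strip minimizes
the transverse second moment for its mass, so that any neutral move must increase this
moment.

In the continuum setting let $p(x)=e\cdot x$. In the lattice setting let $p(x)$ be the value
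of $e\cdot x$ at the centre of the cell containing $x$. The average of $(e\cdot x)^2$ over a
cell is then $p^2+1/12$. In both settings, (H3) and \eqref{e:D2} show that for all finite
$w$ and all $L$,
\begin{equation}\label{e:strip}
D(w)(p^2-L^2)=D(w)\big((e\cdot x)^2\big)=(e\cdot ae)M+O(I).
\end{equation}
Let $j$ be a large integer, $\Omega=[-j^3,j^3)^2$ and $0<\delta<1$. By Fubini's theorem
there is an $L\in[j,j+1]$ for which the set
\[
\Sigma=\big\{x\in\Omega:\big||p(x)|-L\big|\le\delta\big\}
\]
has area $|\Sigma|\le C\delta j^3$. Let $w$ be the indicator of $\Omega\cap\{|p|<L\}$. This
is a finite configuration, and $I\le Cj^3$ by (H1).

Suppose that $\Lambda_z\subset\Omega$. Any jump $v$ under $\kappa_z(w,\cdot)$ is nonpositive
where $|p|<L$ and nonnegative elsewhere, and $|v|\le1$. Therefore
\[
v(p^2-L^2)=\int|v|\,|p^2-L^2|\,dx\ge\delta j\big(\|v\|_1-|\Sigma\cap\Lambda_z|\big).
\]
Since $\|v\|_1\ge v(\1)^2/|\Lambda_z|$, these sites contribute at least
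\[
\delta j\Big(c\sum_{z:\Lambda_z\subset\Omega}n_z-C\delta j^3\Big)
\]
to the left side of \eqref{e:strip}. Every point of the line $\{e\cdot x=L\}$ with
$|x|\le j^3/2$ is within bounded distance of both a full cell and an empty cell. By
\eqref{e:chain} and (H2), the sum of the $n_z$ above is thus at least $cj^3$.

For any other site with $d_z(w)\ne0$, the box $\Lambda_z$ meets both the strip and the
complement of $\Omega$. There are $O(j)$ such sites, and each contributes $O(j^2)$. Fixing
$\delta$ small, we conclude from \eqref{e:strip} that
$(e\cdot ae)M\ge c\delta j^4-Cj^3$. The right side is positive for large $j$.\qed

\end{document}
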